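\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\pr}{\par\vspace{2mm}\noindent [{\bf Proof}]\qquad}
\newcommand{\prend}{\hfill\rule[-2pt]{3pt}{6pt}\par\vspace{3mm}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\1}{{\bf 1}}
\newcommand{\CC}{{\cal C}}
\newcommand{\CI}{{\cal I}}
\newcommand{\CY}{{\cal Y}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\sy}[1]{[\![#1]\!]}
\newtheorem{thm}{Theorem}
\newtheorem{prn}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\begin{document}
\title{Duals and Associativity of Tensor Products\\ for Quasi-lisse Vertex Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It has been conjectured that the ordinary modules of a quasi-lisse vertex operator algebra form a vertex tensor category. We disprove this. The $\Z_2$-permutation orbifold of $L_{-4/3}(\mathfrak{sl}_2)$ is a simple self-dual counterexample, and it belongs to an infinite family. We then prove a corrected statement in the semisimple case. Let $V$ be a simple self-dual vertex operator algebra of CFT type with finitely many irreducible ordinary modules, and suppose that fusion products of irreducible $C_1$-cofinite modules are completely reducible. We show that the contragredient of an irreducible $C_1$-cofinite module is $C_1$-cofinite, and that these modules generate a ribbon fusion category. This theorem assumes no $C_2$-cofiniteness, finite strong generation or growth condition. In particular it applies to every self-dual rational vertex operator algebra of CFT type.
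\end{abstract}

\section{Introduction}
Let $V=\oplus_{n\geq 0}V_n$ be a simple vertex operator algebra (VOA) of CFT type. In \cite{M1}, Miyamoto asked when the modules of a $C_2$-cofinite $V$ have duals, and applied his answer to orbifolds. He started from the assumption that every irreducible module $W$ has a partner $\widetilde W$ with
$$\Hom_V(W\boxtimes \widetilde W,V)\neq 0. \eqno{(1.1)}$$
For self-dual $C_2$-cofinite VOAs both problems are now settled. Rigidity is due to Huang \cite{H2} in the rational case and to McRae \cite{Mc2} in general. Riesen \cite{R} proved that $C_2$-cofiniteness passes to all finite orbifolds.

The next class to consider is that of quasi-lisse VOAs, whose associated varieties have finitely many symplectic leaves. They have finitely many irreducible ordinary modules \cite{AK}, and the class is closed under finite orbifolds of simple VOAs \cite{R}. On the evidence of admissible affine VOAs and $W$-algebras, their ordinary modules have been conjectured to form a vertex tensor category; see \cite{CHY,Cr,ACF}. We will see that this is false.

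What does exist for every $V$ is a braided monoidal category $\CC$ of $C_1$-cofinite modules \cite{M2,H3}. In $\CC$, however, (1.1) is a real problem even when $V\cong V'$. The only irreducible candidate for $\widetilde W$ is the contragredient $W'$, and it is not known in general to be $C_1$-cofinite. The rigidity theorems of \cite{EP,Mc2} need the candidate to be in the category already. We produce it under the following assumptions.\\

\noindent
Hypothesis A:\quad $V$ has finitely many irreducible ordinary modules.\\

\noindent
Hypothesis B:\quad The fusion product of two irreducible $C_1$-cofinite modules is completely reducible.\\

\noindent
{\bf Main Theorem}\quad{\it
Let $V$ be a simple self-dual VOA of CFT type satisfying Hypotheses A and B, and let $W$ be an irreducible $C_1$-cofinite module. Then $W'$ is a direct summand of a fusion power of $W$, and hence is $C_1$-cofinite. The completely reducible $C_1$-cofinite modules form a ribbon fusion category in which duals are contragredients. In particular, their conformal weights are rational.}\\

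A rational VOA satisfies both hypotheses \cite{DLM}, and a quasi-lisse VOA satisfies Hypothesis A. We therefore have:\\

\noindent
{\bf Corollary}\quad{\it
Let $V$ be a simple self-dual VOA of CFT type. If $V$ is rational, or if $V$ is quasi-lisse and its $C_1$-cofinite modules are completely reducible, then $\CC$ is a ribbon fusion category.}\\

For orbifolds we prove the following negative result.\\

\noindent
{\bf Theorem 5}\quad{\it
Let $T$ be a simple self-dual VOA of CFT type with central charge $c\notin 4\Z$. Assume that every $T$-module is a direct sum of copies of $T$. Let $U$ be the fixed point subVOA of $T\otimes T$ under the transposition. Then neither the category of ordinary $U$-modules nor the category of all $U$-modules is a vertex tensor category.}\\

\noindent
Here and below, a module means a grading-restricted generalized module.\\

\noindent
{\bf Corollary 6}\quad{\it
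Let $T=L_k(\mathfrak{sl}_2)$ with $k=-2+2/u$, where $u>0$ and $u\equiv 3\pmod 4$. Then $U$ is a simple self-dual quasi-lisse VOA of CFT type whose ordinary modules do not form a vertex tensor category. Some irreducible ordinary $U$-module is not $C_1$-cofinite.}\\

In a fusion category, a subcategory closed under tensor products and summands is closed under duals \cite[\S 4.11]{EGNO}. In view of Corollary 6, we cannot count on such an ambient category. Instead we prove an inequality between fusion rules in which two of the four modules are arbitrary (Proposition 4), and then count paths in the fusion graph. The inequality rests on the reductions of Nahm \cite{N}, Huang \cite{H1} and Miyamoto \cite{M2}. Since only dimensions are compared, formal solutions suffice and no convergence is needed. The idea of testing finiteness on a permutation orbifold goes back to Longo and Xu \cite{LX} for conformal nets.

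Our results fall short of a full theory in two respects. We do not remove Hypothesis B, so logarithmic quasi-lisse VOAs are not covered in general. We also do not decide Zhu's conjecture that every rational VOA is $C_2$-cofinite.

\section{Preliminary results}
\subsection{Modules and intertwining operators}
A module is a direct sum of finite-dimensional generalized $L(0)$-eigenspaces, with weights bounded below in each coset of $\Z$. It is ordinary if $L(0)$ is semisimple. Irreducible modules are ordinary. For a homogeneous vector $w$ in an irreducible module, $|w|\in\N$ denotes its weight minus the lowest weight. We set
$$C_1(W)={\rm span}\{v_{-1}w\mid v\in V_h,\ h>0,\ w\in W\},$$
and call $W$ $C_1$-cofinite if $\dim W/C_1(W)<\infty$.

Let $\CI_{X,A}^B$ be the space of logarithmic intertwining operators of type $\binom{B}{X\ A}$, and put $N_{X,A}^B=\dim\CI_{X,A}^B$. By \cite{FHL,HLZ},
$$N_{X,A}^B=N_{A,X}^B=N_{X,B'}^{A'},\qquad N_{X,V}^B=\dim\Hom_V(X,B).\eqno{(2.1)}$$
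Intertwining operators among ordinary modules have no logarithmic terms.

For $v\in V_h$, let $v_j^*$ be the operator on $B'$ transposed to $v_j$. It changes weights by $j+1-h$. Evaluation at $1$ identifies $\CI_{X,A}^B$ with the space of linear forms $\psi$ on $B'\otimes X\otimes A$ satisfying
$$\begin{array}{l}
\displaystyle\sum_{j\geq0}\binom{m}{j}\Big((-1)^j\psi(v^*_{l+m-j}b\otimes w\otimes a)-(-1)^{m-j}\psi(b\otimes w\otimes v_{l+j}a)\Big)\\
\displaystyle\qquad=\sum_{j\geq0}\binom{l}{j}\psi(b\otimes v_{m+j}w\otimes a)
\end{array}\eqno{(2.2)}$$
for all $l,m\in\Z$ and $v\in V$. These are the $P(1)$-intertwining maps of \cite{HLZ}.

Suppose that $A$ and $B$ are irreducible and $X$ is $C_1$-cofinite. Then $N_{X,A}^B<\infty$. Indeed, the case $m=0$ of (2.2) reduces $a$ and $b$ to the lowest weight spaces. The case $(l,m)=(h-1,-1)$ then reduces $w$ to a complement of $C_1(X)$.

\subsection{Fusion products and rigidity}
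We quote three results.

\begin{enumerate}
\item[(T1)] \cite{M2} Let $W^1,W^2$ be $C_1$-cofinite and let $Z$ be an $\N$-graded weak module. If $Z$ is spanned by the coefficients of an intertwining operator of type $\binom{Z}{W^1\ W^2}$, then $Z$ is $C_1$-cofinite. In particular it is a module in our sense.
\item[(T2)] \cite{H3} The category $\CC$ of $C_1$-cofinite modules is a braided monoidal category with twist $e^{2\pi iL(0)}$, constructed as in \cite{HLZ}. There is $\CY^{\boxtimes}\in\CI_{W^1,W^2}^{W^1\boxtimes W^2}$ which induces $\Hom_V(W^1\boxtimes W^2,Z)\cong\CI_{W^1,W^2}^Z$ for $Z\in\CC$.
\item[(T3)] \cite[Theorem 1.1]{EP} Consider a $\C$-linear braided category with finite direct sums, split idempotents, finite-dimensional morphism spaces and $\End(\1)=\C$. An indecomposable object $X$ is rigid if $\1$ is a direct summand of $Y\otimes X$ for some $Y$, and $\dim\End(X^{\otimes n})<n!$ for some $n$.
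\end{enumerate}

By (T1), the isomorphism in (T2) holds for every $\N$-graded $Z$.

\section{Four-point coinvariants}
In Sections 3 and 4, $V$ is any VOA of CFT type. We fix irreducible modules $A,B,W^1,W^2$ and assume only that $W^1$ and $W^2$ are $C_1$-cofinite. We place $B',W^1,W^2,A$ at the points $\infty,1+t,1,0$, respectively.

\subsection{The connection}
Set $R_0=\C[t,(1+t)^{-1}]$ and $R=R_0[t^{-1}]$. Let
$$f(x)=x^l(x-1)^m(x-1-t)^n\qquad(l,m,n\in\Z).$$
For $p=1+t,1,0$, write the Laurent expansion of $f$ at $p$ as $\sum_jf_{p,j}(x-p)^j$. Write its expansion at $\infty$ as $\sum_jf_{\infty,j}x^j$. All coefficients lie in $R$. For $v\in V$, put
$$v^p[f]=\sum_jf_{p,j}v_j,\qquad v^\infty[f]=\sum_jf_{\infty,j}v_j^*,$$
each acting on the module placed at the corresponding point. Let $H$ be the quotient of $R\otimes B'\otimes W^1\otimes W^2\otimes A$ by the relations
$$v^\infty[f]-v^0[f]=v^{1+t}[f]+v^1[f].\eqno{(3.1)}$$

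Let $\nabla=\partial_t+L(-1)$, where $L(-1)$ acts on $W^1$. We have $[\nabla,v^p[f]]=v^p[\partial_tf]$ at all four points. At $p=1+t$ this uses $[L(-1),v_j]=-jv_{j-1}$. Hence $\nabla$ is a connection on $H$.

We write $[b,w^1,w^2,a]$ for the class of a tensor. For homogeneous vectors we define the {\it symbol}
$$\sy{b,w^1,w^2,a}=t^{|w^1|+|w^2|}[b,w^1,w^2,a],$$
and call $|w^1|+|w^2|$ its degree. Let $H^k$ be the $R_0$-span of the symbols with $|a|,|b|\leq k$.

\subsection{Finiteness}
\begin{lmm}
Each $H^k$ is finitely generated over $R_0$ and stable under $t\nabla$. Moreover, $H=RH^0$.
\end{lmm}

\pr
Let $v\in V_h$ with $h>0$, and apply (3.1) with $f=x^{h-1}/(x-1-t)$. The four expansions are as follows.
\begin{itemize}
\item At $0$, only $v_j$ with $j\geq h-1$ occur. They do not increase $|a|$, and their coefficients lie in $R_0$.
\item At $\infty$, only $v_j^*$ with $j\leq h-2$ occur. They decrease $|b|$, and their coefficients lie in $R_0$.
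\item At $1+t$, we get $(1+t)^{h-1}v_{-1}$ plus an $R_0$-combination of the $v_j$ with $j\geq0$.
\item At $1$, only $v_j$ with $j\geq0$ occur, with coefficients in $-t^{-j-1}(1+t\C[t])$.
\end{itemize}
Multiplying by $t^{h+|w^1|+|w^2|}(1+t)^{1-h}$ gives
$$\sy{b,v_{-1}w^1,w^2,a}=\sum_{j\geq0}\sy{b,w^1,v_jw^2,a}+t\,\xi.\eqno{(3.2)}$$
The same computation with $f=x^{h-1}/(x-1)$ gives
$$\sy{b,w^1,v_{-1}w^2,a}=-\sum_{j\geq0}(-1)^j\sy{b,v_jw^1,w^2,a}+t\,\eta.\eqno{(3.3)}$$
Here $\xi$ and $\eta$ are $R_0$-combinations of symbols in which $|a|$ and $|b|$ have not increased. Every symbol on the right of (3.2) or (3.3) has smaller degree than the one on the left.

Choose finite-dimensional graded complements $P^i$ of $C_1(W^i)$. By induction on the degree, $H^k$ is generated by the symbols with $w^i\in P^i$ and $|a|,|b|\leq k$. It is stable under $t\nabla$ because
$$t\nabla\sy{b,w^1,w^2,a}=(|w^1|+|w^2|)\sy{b,w^1,w^2,a}+\sy{b,L(-1)w^1,w^2,a}.\eqno{(3.4)}$$

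Finally, since $A$ is irreducible, a vector $a$ with $|a|>0$ is a sum of vectors $v_l\tilde a$ with $|\tilde a|=0$ and $l<\wt(v)-1$. In (3.1) with $f=x^l$, the operator $v_l^*$ decreases $|b|$. So $[b,w^1,w^2,a]$ is an $R$-combination of classes with smaller $|a|+|b|$. If $|b|>0$, the same argument applies with $A$ and $B'$ exchanged. Hence $H=RH^0$.
\prend

Thus $H$ has finite rank $\rho$ over $R$, and $\nabla$ has a regular singularity at $t=0$. For a differential $R$-algebra $S$, a {\it solution in $S$} means an $R$-linear map $\Phi:H\to S$ with $\Phi\nabla=\partial_t\Phi$.

\section{Two expansions}
\subsection{Products}
\begin{lmm}
If $M$ runs over a finite set of inequivalent irreducible modules, then $\sum_MN_{W^2,A}^MN_{W^1,M}^B\leq\rho$.
\end{lmm}

\pr
Put $y=1+t$, and let $S$ be the ring of finite sums of series in $y^s\C((y^{-1}))$, $s\in\C$. Ordering $\C$ lexicographically embeds $S$ in a field of Hahn series whose constants are $\C$. So the solutions in $S$ form a space of dimension at most $\rho$.

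For $\CY_1\in\CI_{W^1,M}^B$ and $\CY_2\in\CI_{W^2,A}^M$, consider
$$\langle b,\CY_1(w^1,y)\CY_2(w^2,1)a\rangle\in S.$$
The Jacobi identities for $\CY_1$ and $\CY_2$, with $f$ expanded in $|y|>|x|>1$ between the two operators, give (3.1). Together with the $L(-1)$-derivative property, this shows that the product is a solution.

It remains to see that the resulting map on $\oplus_M\CI_{W^1,M}^B\otimes\CI_{W^2,A}^M$ is injective. Write an element of its kernel as $\sum_i\CY_1^i\otimes\CY_2^i$, with intermediate modules $M^i$, so that the $\CY_2^i$ belonging to each $M$ are linearly independent.

The coefficients of $\oplus_i\CY_2^i$ span $\oplus_iM^i$. Otherwise a nonzero homomorphism from $\oplus_iM^i$ to some $M$ would kill them, which is a linear dependence. For homogeneous $b$ and $w^1$, different weights in $\oplus_iM^i$ contribute different powers of $y$. Hence $\sum_i\CY_1^i(w^1,y)$ kills every homogeneous component of $\oplus_i\CY^i_2(w^2,1)a$. It follows that every $\CY_1^i$ is zero.
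\prend

\subsection{Iterates}
\begin{lmm}
$\rho\leq N_{W^1\boxtimes W^2,A}^B$.
\end{lmm}

\pr
Since the singularity at $t=0$ is regular, there are $\rho$ linearly independent solutions, each with values in $t^s\C((t))[\log t]$ for some $s\in\C$. Let $\Phi$ be one of them. Its degree in $\log t$ is bounded because $H$ is finitely generated. It suffices to find $\CY_3\in\CI_{W^1\boxtimes W^2,A}^B$ with
$$\Phi[b,w^1,w^2,a]=\langle b,\CY_3(\CY^{\boxtimes}(w^1,t)w^2,1)a\rangle,\eqno{(4.1)}$$
since the right side is linear in $\CY_3$.\\

\noindent
{\it Step 1. There is $s_*\in s+\Z$ such that $\Phi(H^k)\subseteq t^{s_*}\C[[t]][\log t]$ for all $k$.}

By Lemma 1 there is a least exponent $s_k$ occurring in $\Phi(H^k)$. Let $p$ be the largest power of $\log t$ occurring together with $t^{s_k}$. Choose $a,b$ with $|a|,|b|\leq k$ such that
$$\lambda(w^1\otimes w^2)=\mbox{the coefficient of }t^{s_k}\log^pt\mbox{ in }\Phi\sy{b,w^1,w^2,a}$$
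is a nonzero linear form. By (3.2) and (3.3), for $v$ of positive weight,
$$\begin{array}{l}
\lambda(v_{-1}w^1\otimes w^2)=\sum_{j\geq0}\lambda(w^1\otimes v_jw^2),\\[1mm]
\lambda(w^1\otimes v_{-1}w^2)=-\sum_{j\geq0}(-1)^j\lambda(v_jw^1\otimes w^2).
\end{array}$$
A form satisfying these equations is determined by its restriction to $P^1\otimes P^2$. So the equations define a finite-dimensional space, which does not depend on $k$, $a$ or $b$.

By (3.4) we also have $\lambda\circ E=s_k\lambda$, where
$$E(w^1\otimes w^2)=(|w^1|+|w^2|)\,w^1\otimes w^2+L(-1)w^1\otimes w^2.$$
Eigenvectors with distinct eigenvalues are linearly independent. Hence the $s_k$ take finitely many values, and we let $s_*$ be the least.\\

\noindent
{\it Step 2. The coefficients of $\Phi$ span a module.}

Put $F=(B'\otimes A)^*$, the full dual space. Regarding $\Phi[b,w^1,w^2,a]$ as a function of $b\otimes a$, Step 1 gives a series
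$$\CY(w^1,t)w^2\in t^{s_*-|w^1|-|w^2|}F[[t]][\log t].$$
It satisfies $\CY(L(-1)w^1,t)=\partial_t\CY(w^1,t)$. For $e=x^l(x-1)^m$ and $\varphi\in F$, define
$$v[e]\varphi=\varphi\circ(v^\infty[e]-v^0[e]),\qquad v_m\varphi=v[(x-1)^m]\varphi.$$
Apply $\Phi$ to (3.1) with $f=(x-1)^m(x-1-t)^n$, and expand the coefficients at $0$ and $\infty$ in powers of $t$. We obtain
$$\begin{array}{l}
\displaystyle\sum_{j\geq0}\binom{n}{j}\Big((-t)^jv_{m+n-j}\CY(w^1,t)w^2-(-t)^{n-j}\CY(w^1,t)v_{m+j}w^2\Big)\\
\displaystyle\qquad=\sum_{j\geq0}\binom{m}{j}t^{m-j}\CY(v_{n+j}w^1,t)w^2.
\end{array}\eqno{(4.2)}$$
This is the Jacobi identity for $\CY$.

Let $Z_d\subseteq F$ be spanned by the coefficients of $t^{s_*+d-|w^1|-|w^2|}\log^pt$ in $\CY(w^1,t)w^2$, for all $w^1,w^2,p$. Then $Z_d=0$ for $d<0$. The case $n=0$ of (4.2) shows that
$$v_mZ_d\subseteq Z_{d+\wt(v)-m-1},\qquad \1_m=\delta_{m,-1}\ \mbox{ on }Z_d.$$
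It also shows that $\omega_1$ acts on $Z_d$ with the single generalized eigenvalue $s_*+d+h_1+h_2$, where $h_i$ is the lowest weight of $W^i$. So $Z=\oplus_{d\geq0}Z_d$ is $\N$-graded and carries fields $Y^Z(v,x)=\sum_mv_mx^{-m-1}$.

We check the Jacobi identity for $Y^Z$. By (4.2), if $n$ is large in terms of $v$ and $w^1$, then
$$(x-t)^nY^Z(v,x)\CY(w^1,t)=(x-t)^n\CY(w^1,t)Y(v,x).\eqno{(4.3)}$$
For $u,v\in V$ and $Q=(x_1-t)^n(x_2-t)^n$, two applications of (4.3) give
$$Q\,Y^Z(u,x_1)Y^Z(v,x_2)\CY(w^1,t)w^2=Q\,\CY(w^1,t)Y(u,x_1)Y(v,x_2)w^2.\eqno{(4.4)}$$
A polynomial in $t$ with invertible constant term can be cancelled from a series which is lower truncated in $t$. Choose $r$ with $u_jv=0$ for all $j\geq r$. Locality on $W^2$ and (4.4) then give
$$(x_1-x_2)^r[Y^Z(u,x_1),Y^Z(v,x_2)]=0.\eqno{(4.5)}$$

On $W^2$ we also have
$$\big((x_1-x_2)^rY(u,x_1)Y(v,x_2)\big)\big|_{x_1=x_2+x_0}=x_0^rY(Y(u,x_0)v,x_2).\eqno{(4.6)}$$
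Multiply (4.4) by $(x_1-x_2)^r$ and substitute $x_1=x_2+x_0$. This is allowed because, by (4.5), each coefficient in $t$ lies in $Z((x_1,x_2))$. Use (4.6) on the right side, and work modulo a fixed power of $x_0$. Only finitely many $u_jv$ then occur. After multiplying by a further power of $x_2-t$, we may move their fields to the left of $\CY$ by (4.3). Cancelling the polynomial factors proves (4.6) for $Y^Z$.

Together, (4.5) and (4.6) are equivalent to the Jacobi identity. Thus $Z$ is an $\N$-graded weak module and $\CY$ is an intertwining operator. By (T1) and (T2), $\CY=\pi\CY^{\boxtimes}$ for some homomorphism $\pi:W^1\boxtimes W^2\to Z$.\\

\noindent
{\it Step 3. Evaluation is an intertwining map.}

For $e=x^l(x-1)^m$, relation (3.1) gives
$$v[e]\CY(w^1,t)w^2=\CY(v^{1+t}[e]w^1,t)w^2+\CY(w^1,t)v^1[e]w^2.$$
Expand $e=\sum_{j\geq0}\binom{l}{j}(x-1)^{m+j}$. By (4.2) with $n=0$, the right side equals $\sum_j\binom{l}{j}v_{m+j}\CY(w^1,t)w^2$. Therefore
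$$v[e]\varphi=\sum_{j\geq0}\binom{l}{j}v_{m+j}\varphi\qquad(\varphi\in Z).$$
This is (2.2) for the form $b\otimes\varphi\otimes a\mapsto\varphi(b\otimes a)$. Composing the corresponding intertwining operator with $\pi$ gives $\CY_3$ as in (4.1).
\prend

Lemmas 2 and 3 prove the following.

\begin{prn}
Let $A,B,W^1,W^2$ be irreducible modules over a VOA of CFT type, with $W^1$ and $W^2$ $C_1$-cofinite. If $M$ runs over a finite set of inequivalent irreducible modules, then
$$\sum_MN_{W^2,A}^M\,N_{W^1,M}^B\ \leq\ N_{W^1\boxtimes W^2,A}^B.$$
\end{prn}

\section{Proof of the Main Theorem}
For $X\in\CC$, let $N_X=(N_{X,A}^B)_{A,B}$. The rows $A$ and the columns $B$ run over {\it all} irreducible modules, whether $C_1$-cofinite or not. By Hypothesis A and \S2.1, this is a finite matrix with entries in $\N$. Write $\|N\|$ for the sum of the entries of a matrix $N$, and put
$$K=\max\{\|N_X\|\mid X\in\CC\mbox{ irreducible}\}.$$

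Fix an irreducible $W\in\CC$. By Hypothesis B, each $W^{\boxtimes n}$ is completely reducible. Let $\ell_n$ be its length, so that $\ell_0=\ell_1=1$. The fusion product of two irreducible objects of $\CC$ has length at most $K$, whence
$$\ell_n\leq K\ell_k\ell_{n-k}\qquad(0\leq k\leq n).\eqno{(5.1)}$$
Proposition 4, applied to the irreducible summands of $W^{\boxtimes(n-1)}$, gives $(N_W)^n\leq N_{W^{\boxtimes n}}$ entrywise by induction on $n$. Consequently
$$\|(N_W)^n\|\leq K\ell_n.\eqno{(5.2)}$$

Consider the directed graph on the irreducible modules with $N_{W,A}^B$ arrows from $A$ to $B$. The left side of (5.2) counts its paths of length $n$.

By (T1), a path starting at $V$ stays in $\CC$. By (T2), the number of paths of length $k$ from $V$ to $B$ is the multiplicity of $B$ in $W^{\boxtimes k}$. So exactly $\ell_k$ paths of length $k$ start at $V$.

By (2.1), the map $A\mapsto A'$ reverses all arrows. Since $V\cong V'$, exactly $\ell_k$ paths of length $k$ end at $V$. These paths may lie outside $\CC$, which is why Proposition 4 is needed. We conclude that
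$$\mbox{exactly $\ell_k\ell_{n-k}$ paths of length $n$ are at $V$ after $k$ steps.}\eqno{(5.3)}$$
Taking $k=1$ and using (5.2) gives $\ell_{n-1}\leq K\ell_n$. Hence $\ell_n>0$ for all $n$.

Now put $n=K^2$, and suppose that $V$ is not a summand of $W^{\boxtimes j}$ for any $1\leq j\leq n$. Then a path of length $n$ visits $V$ at most once, so the sets of paths in (5.3) are disjoint for different $k$. By (5.1) and (5.2),
$$\frac{(n+1)\ell_n}{K}\ \leq\ \sum_{k=0}^n\ell_k\ell_{n-k}\ \leq\ \|(N_W)^n\|\ \leq\ K\ell_n.$$
This says $K^2+1\leq K^2$, a contradiction.

Thus $V$ is a summand of $W^{\boxtimes j}$ for some $j\geq1$. Some irreducible summand $X$ of $W^{\boxtimes(j-1)}$ then has $N_{W,X}^V\neq0$. By (2.1),
$$N_{W,X}^V=N_{W,V}^{X'}=\dim\Hom_V(W,X').\eqno{(5.4)}$$
So $X\cong W'$, which proves the first assertion.

By Hypothesis B, the completely reducible objects form a semisimple braided monoidal subcategory of $\CC$. By (5.4), $V$ is a summand of $W'\boxtimes W$. By (5.1),
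$$\dim\End_V(W^{\boxtimes n})\leq\ell_n^2\leq K^{2n}<n!$$
for large $n$. Hence $W$ is rigid by (T3), and (5.4) identifies its dual with $W'$.

The twist acts on $W$ and $W'$ by the same scalar, so we have a ribbon fusion category. In such a category the twist has finite order by Vafa's theorem \cite[\S8.18]{EGNO}. Therefore the conformal weights are rational, and the Main Theorem is proved.

\section{Orbifold model}
Let $T$ be a simple self-dual VOA of CFT type. Let $g$ be the transposition on $T\otimes T$, and write
$$T\otimes T=U\oplus J$$
for the eigenspace decomposition with eigenvalues $1$ and $-1$. Then $U$ is a simple VOA and $J$ is an irreducible $U$-module \cite{DM}. Both are self-dual, since the invariant bilinear form on $T\otimes T$ is $g$-invariant.

By a vertex tensor category we mean a category of modules carrying the braided tensor structure of \cite{HLZ}. Thus $\boxtimes$ represents intertwining operators, associativity identifies products with iterates, and $\theta=e^{2\pi iL(0)}$ satisfies the balancing equation. If the ordinary $U$-modules, or all $U$-modules, form such a category, then the following hold in it.

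\begin{enumerate}
\item[(O1)] \cite{Mc1} $J\boxtimes J\cong U$.
\item[(O2)] \cite{HKL,CKM} If the monodromy of $J$ with $X$ is the identity, then the $U$-action on $X\oplus(J\boxtimes X)$ extends to a $T\otimes T$-module structure.
\end{enumerate}

We also use the theorem of Barron, Dong and Mason \cite{BDM}. It gives an equivalence from ordinary $T$-modules to ordinary $g$-twisted $T\otimes T$-modules. The equivalence keeps the underlying space and replaces $L(0)$ by $L(0)/2+c/16$, where $c$ is the central charge of $T$.\\

\noindent
{\bf Theorem 5}\quad{\it
Assume that $c\notin4\Z$ and that every $T$-module is a direct sum of copies of $T$. Then neither the category of ordinary $U$-modules nor the category of all $U$-modules is a vertex tensor category.}

\pr
We first note that every $T\otimes T$-module $M$ is a direct sum of copies of $T\otimes T$. Each generalized eigenspace of $L(0)$ of the second factor is a module for the first factor, and so is a direct sum of copies of $T$. Hence $M\cong T\otimes M^0$, where $M^0$ is the kernel of $L(0)$ of the first factor. The space $M^0$ is a module for the second factor, and the claim follows.

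Let $\Sigma$ be the $g$-twisted module corresponding to $T$. By \cite{BDM} it is the only irreducible ordinary $g$-twisted module. Its contragredient is again $g$-twisted, since $g=g^{-1}$. Therefore $\Sigma'\cong\Sigma$.

Write $\Sigma=\Sigma^+\oplus\Sigma^-$, where the weights of $\Sigma^+$ lie in $c/16+\Z$ and those of $\Sigma^-$ lie in $c/16+\frac12+\Z$. Both summands are nonzero, because $T_0\neq0$ and $L(-1)\omega\neq0$. The modes of $U$ preserve the summands and those of $J$ exchange them. For $0\neq m\in\Sigma$, the vectors $v_nm$ with $v\in T\otimes T$ span $\Sigma$ (cf.\ \cite{DM}). Hence $\Sigma^\pm$ are irreducible ordinary $U$-modules and $\CI_{J,\Sigma^+}^{\Sigma^-}\neq0$. Comparing weights in $\Sigma'\cong\Sigma$ gives $(\Sigma^+)'\cong\Sigma^+$.

Suppose now that one of the two categories is a vertex tensor category. By (O1), $J\boxtimes\Sigma^+$ is irreducible, so it is isomorphic to $\Sigma^-$. The balancing equation shows that the monodromy of $J$ with $\Sigma^+$ is
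$$\theta_{\Sigma^-}\theta_J^{-1}\theta_{\Sigma^+}^{-1}=-1.$$
By the hexagon identities, the monodromy of $J$ with $X=\Sigma^+\boxtimes\Sigma^+$ is the identity. By (O2) and the first paragraph, $X$ is a direct sum of copies of $U$ and $J$. By (2.1), their multiplicities are
$$N_{\Sigma^+,\Sigma^+}^U=\dim\End_U(\Sigma^+)=1,\qquad
N_{\Sigma^+,\Sigma^+}^J=\dim\Hom_U(J\boxtimes\Sigma^+,\Sigma^+)=0.$$
So $\Sigma^+\boxtimes\Sigma^+\cong U$.

The self-braiding of the invertible object $\Sigma^+$ is a scalar $\mu$. Self-braidings define a quadratic form on the group of invertible objects \cite[\S8.4]{EGNO}, so $\mu^4=1$. The balancing equation on $\Sigma^+\boxtimes\Sigma^+\cong U$ reads $\mu^2\theta_{\Sigma^+}^2=1$. Hence
$$1=\theta_{\Sigma^+}^4=e^{\pi ic/2},$$
which contradicts $c\notin4\Z$.
\prend

\noindent
{\bf Corollary 6}\quad{\it
Let $T=L_k(\mathfrak{sl}_2)$ with $k=-2+2/u$, where $u>0$ and $u\equiv3\pmod4$. Then $U$ is a simple self-dual quasi-lisse VOA of CFT type whose ordinary modules do not form a vertex tensor category. Some irreducible ordinary $U$-module is not $C_1$-cofinite.}

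\pr
The central charge of $T$ is $3-3u\equiv2\pmod4$. The level is admissible, so $T$ and $T\otimes T$ are quasi-lisse \cite{Ar,AK}. Hence $U$ is quasi-lisse by \cite{R}.

By \cite{AM}, the only finite-dimensional irreducible module for the Zhu algebra of $T$ is the trivial one. Let $M\neq 0$ be a $T$-module, and take its lowest weight space in any coset of $\Z$ in which it has weights. By Weyl's theorem $\mathfrak{sl}_2$ acts trivially there. So this space has weight $0$ and is killed by all nonnegative modes of the currents. It generates a direct sum of copies of $T$. The quotient of $M$ by this submodule has no vectors of weight $0$, so it vanishes by the same argument. Theorem 5 therefore applies.

By \cite{AK}, $U$ has finitely many irreducible modules. The length of any $U$-module is then bounded by the total dimension of its weight spaces at their lowest weights. $C_1$-cofiniteness is preserved by extensions. If every irreducible $U$-module were $C_1$-cofinite, then every $U$-module would be, and (T2) would contradict Theorem 5.
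\prend

\end{document}
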